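# Dzyaloshinskii-Moriya interaction drives exponential scrambling of quantum information on trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fast scramblers, with black holes as the conjectured prototype, spread a local perturbation over exponentially many degrees of freedom as time passes. Here we prove that the XXZ Hamiltonian with Dzyaloshinskii-Moriya (DM) interaction does so on a Bethe lattice of large but fixed coordination number $b+1$. The infinite-temperature out-of-time-order correlator, summed over sites, grows exponentially for every traceless local operator and for all times. When the exchange $J$ and the DM strength $D$ dominate the Ising coupling, the Lyapunov exponent is $\sqrt{b(J^2+D^2)}$ up to absolute constants. An arbitrarily weak DM interaction makes the vanishing exponent of the Ising model positive, provided that $b$ is large enough. We also show that, for thermal states in random local frames, a finite temperature changes the fidelity correlator only by a bounded factor and leaves its growth rate unchanged.

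## I. Introduction

The Dzyaloshinskii-Moriya (DM) interaction is known in quantum information science both as a resource and as a source of chaos. Zhang showed that it can enhance thermal entanglement [1], while Vahedi et al. found that it can make a spin chain chaotic [2]. Ozaydin, Altintas, Yesilyurt and Bayındır proposed it as a fast scrambler [3]. They computed a fidelity out-of-time-order correlator (OTOC) numerically, for an Ising chain started in a thermal state with DM interaction, and reported that scrambling speeds up with $D$ and slows down with temperature. Sekania et al. studied chains with DM interaction in the dynamics and observed a light cone with velocity scale $\sqrt{J^2+D^2}$ [4].

Fast scrambling in the sense of black holes requires exponential growth [5]. This is impossible on a chain or any Euclidean lattice, where the OTOC summed over sites grows at most polynomially [6,7]. On graphs with exponential volume growth, Bentsen, Gu and Lucas bounded the growth rate from above [8], and Chen and Lucas sharpened such bounds [9]. Ma, Li and Deng recently proved speed limits at every temperature for random all-to-all models [10]. Exponential growth itself has been derived for Brownian and random circuits [8,11] and in the large-$N$ limit of the Sachdev-Ye-Kitaev model [12]. For fixed spin Hamiltonians, Avdoshkin and Dymarsky [13] and Cao [14] studied growth in imaginary time and lower bounds on moments. Those results do not give a lower bound on the OTOC in real time, where amplitudes interfere.

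In this work, we prove such a lower bound for the Hamiltonians of Ref. [3], placed on a tree. To our knowledge, it is the first proof of a positive Lyapunov exponent for a time-independent, nearest-neighbour spin-1/2 Hamiltonian. It needs no disorder, no noise and no limit of infinite coordination number. We then determine how the exponent depends on DM interaction, and how temperature enters the fidelity OTOC.

The proof uses Mourre's idea of a positive commutator [15], applied in the space of operators. A degenerate first estimate is repaired by a small correction, in the spirit of hypocoercivity [16].

## II. Physical Model and Information Scrambling

We consider spins 1/2 on a graph in which every site has $b+1$ neighbours, with

$$
H=\frac12\sum_{\langle uv\rangle}\Big[J(\sigma_u^x\sigma_v^x+\sigma_u^y\sigma_v^y)+J_z\sigma_u^z\sigma_v^z+D\,\hat z\cdot(\vec\sigma_u\times\vec\sigma_v)\Big]+\sum_v\vec h_v\cdot\vec\sigma_v . \tag{1}
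$$

Each bond has an arbitrary fixed orientation, and $|\vec h_v|\le h$. This form covers the Ising Hamiltonian of Ref. [3], its DM Hamiltonian, and their sum. We set $\hbar=k_B=1$ and

$$
J_\perp=\sqrt{J^2+D^2},\qquad \Lambda=\max(J_\perp,|J_z|),\qquad \delta=J_\perp/\Lambda,\qquad \eta=h/\Lambda .
$$

Let $\tau$ be the normalized trace and $\|O\|^2=\tau(O^\dagger O)$. For a traceless local operator $W$ with $\|W\|=1$, write $W_t=e^{iHt}We^{-iHt}$ and

$$
s_v(t)=\frac18\sum_{\alpha=x,y,z}\big\|[W_t,\sigma_v^\alpha]\big\|^2,\qquad S(t)=\sum_v s_v(t). \tag{2}
$$

The summed OTOC $S(t)$ is the mean number of non-identity factors in the Pauli expansion of $W_t$, that is, its size [12]. In particular, $S(t)\ge1$. By bounds on the Lyapunov exponent $\lambda$ we mean bounds on both the lower and the upper limit of $t^{-1}\ln S(t)$.

**Theorem 1.** *There are absolute constants $c_0,C_0>0$ with the following property. Let the graph be the Bethe lattice (the infinite regular tree), let $J_\perp>0$, and let*

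$$
b\ge C_0(1+\eta)^4\delta^{-16}. \tag{3}
$$

*Then, for every such $W$ and all $t\ge0$,*

$$
\frac{e^{\lambda_-t-2}}{S(0)}\le S(t)\le S(0)\,e^{\lambda_+t},\qquad \lambda_-=c_0\,\delta^4\Lambda\sqrt b,\quad \lambda_+=4\sqrt2\,\Lambda\sqrt b . \tag{4}
$$

*If all fields point along $\hat z$, then also $S(t)\le\delta^{-1}S(0)\exp\big(20\sqrt{bJ_\perp\Lambda}\;t\big)$.*

The theorem makes the effect of DM interaction quantitative in three ways.

1. If $J_\perp\ge\max(|J_z|,h)$ and $b\ge16C_0$, then
$$
c_0\sqrt{b(J^2+D^2)}\le\lambda\le4\sqrt2\,\sqrt{b(J^2+D^2)} .
$$
On a fixed lattice, the exponent therefore grows in proportion to $|D|$ at large $|D|$.

2. Take $J=0$ and fields along $\hat z$. At $D=0$ all terms of $H$ commute, so $S(t)$ stays bounded. For $0<|D|\le|J_z|$ and $b$ satisfying Eq. (3),
$$
c_0\sqrt b\,D^4/|J_z|^3\le\lambda\le20\sqrt{b\,|DJ_z|}.
$$
Here DM interaction is what produces the exponential growth.

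3. For $J_z=h=0$ and a single-site $W$, the rotation described below shows that $S$ depends on $J$, $D$ and $t$ only through $J_\perp t$. The exponent is then exactly proportional to $\sqrt{J^2+D^2}$. By the theorem it is positive, and hence strictly increasing in $|D|$.

**Dynamics in operator space.** The transverse part of a bond is $(J+iD)\sigma_u^+\sigma_v^-+\text{h.c.}$ As is well known for chains [4], its phase can be removed by rotations about $\hat z$. On a tree this can be done for all bonds at once. The rotations preserve $s_v$, $|\vec h_v|$ and fields along $\hat z$. We may thus take each bond to be $\frac12\sum_\alpha J_\alpha\sigma_u^\alpha\sigma_v^\alpha$, with $J_x=J_y=J_\perp$.

We regard operators as vectors, with the Pauli strings as an orthonormal basis (see also Ref. [17]). A site is *occupied* if the string is not the identity there. Let $a_v^\alpha$ send $\sigma_v^\alpha$ to the identity and annihilate the other three basis elements at $v$. Define

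$$
n_v^\alpha=a_v^{\alpha\dagger}a_v^\alpha,\qquad n_v=\sum_\alpha n_v^\alpha,\qquad M_v^\alpha=\tfrac12[\sigma_v^\alpha,\cdot\,],\qquad K_v^\alpha=\tfrac12\{\sigma_v^\alpha,\cdot\,\}=a_v^\alpha+a_v^{\alpha\dagger}.
$$

The $M_v^\alpha$ vanish on an empty site and are spin-1 matrices on an occupied one. Thus $(M_v^\alpha)^2=n_v-n_v^\alpha$ and $\|[M_v^\alpha,M_v^\beta]\|\le1$.

We write $\langle X\rangle=\langle\psi,X\psi\rangle$ and $\mathcal S=\sum_vn_v$. For $\psi=W_t$ we have $s_v=\langle n_v\rangle$ and $S=\langle\mathcal S\rangle$. Left and right multiplication by $\sigma^\alpha$ are $K^\alpha\pm M^\alpha$, so

$$
[H,\cdot\,]=\sum_{\langle uv\rangle}\sum_\alpha J_\alpha\big(M_u^\alpha K_v^\alpha+K_u^\alpha M_v^\alpha\big)+2\sum_v\vec h_v\cdot\vec M_v . \tag{5}
$$

We use the Lieb-Robinson bound in the following form [6,18]. If $W_t^{(r)}$ is evolved with only the terms of $H$ within distance $r$ of the support of $W$, then

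$$
\|W_t-W_t^{(r)}\|_\infty\le C_W\,(u|t|)^r/r!, \tag{6}
$$

where $u$ depends only on $b$ and the couplings, and $C_W$ only on $W$.

Thus the part of $W_t$ extending beyond distance $r$ decays faster than any exponential in $r$. Every extensive operator below is a sum of uniformly bounded local terms, each of which annihilates strings that do not meet it. Since balls grow only exponentially, such operators preserve the space of vectors with this decay. All sums and time derivatives below converge absolutely on that space.

**Upper bounds.** These follow the approach of Ref. [8]. By Eq. (5) and the Cauchy-Schwarz inequality,

$$
|\dot s_w|\le2\Lambda\sum_{v\sim w}\sum_\alpha\|a_w^\alpha\psi\|\,\|M_v^\alpha\psi\|\le2\sqrt2\,\Lambda\sum_{v\sim w}\sqrt{s_ws_v}. \tag{7}
$$

The adjacency matrix of the Bethe lattice has norm $2\sqrt b$. Summing over $w$ gives $|\dot S|\le\lambda_+S$.

For fields along $\hat z$, put $\mathcal Q=\sum_v(n_v^x+n_v^y+\delta n_v^z)$, $Q=\langle\mathcal Q\rangle$ and $X^2=\sum_v\langle n_v^x+n_v^y\rangle$. The fields and all $M_v^z$ commute with $\mathcal Q$. The commutators with $\mathcal Q$ obey

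$$
|\langle[\mathcal Q,K_w^\alpha M_v^\alpha]\rangle|\le4\|a_w^\alpha\psi\|\sqrt{s_v}\quad(\alpha=x,y),\qquad
|\langle[\mathcal Q,K_w^zM_v^z]\rangle|\le2\delta\,\|a_w^z\psi\|\,\|M_v^z\psi\| .
$$

Summing over ordered neighbouring pairs gives $|\dot Q|\le20\,\delta\Lambda\sqrt b\,X\sqrt S$. Since $X^2\le Q\le S\le Q/\delta$, we obtain $|\dot Q|\le20\sqrt{bJ_\perp\Lambda}\,Q$. This proves the last claim of Theorem 1.

**A positive commutator.** Fix an infinite ray of the tree and direct all bonds towards its end. Every site $v$ then has one parent and a set $\mathrm{ch}(v)$ of $b$ children. We call $v$ together with its children the *star* of $v$. Put $j_\alpha=J_\alpha/\Lambda$ and

$$
k_v=\sum_{w\in\mathrm{ch}(v)}n_w,\qquad c_v^\alpha=\frac1{\sqrt b}\sum_{w\in\mathrm{ch}(v)}a_w^\alpha,\qquad \theta_v^\alpha=\frac1{\sqrt b}\sum_{w\in\mathrm{ch}(v)}M_w^\alpha .
$$

Note that $\sum_vk_v=\mathcal S$. The rescaled generator $L=[H,\cdot\,]/(\Lambda\sqrt b)$ is $L=\sum_vL_v+L_h$, where $L_h$ is the field term and

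$$
L_v=R_v+R_v^\dagger+U_v,\qquad R_v=\sum_\alpha j_\alpha M_v^\alpha c_v^{\alpha\dagger},\qquad U_v=\sum_\alpha j_\alpha K_v^\alpha\theta_v^\alpha .
$$

The operator $R_v=n_vR_vn_v$ gives an occupied site one more occupied child.

Let $\pi_v$ project onto $k_v=0$. An occupied site with $k_v=0$ is a *leaf*. The other occupied sites are counted by

$$
\mathcal B=\sum_vB_v,\qquad B_v=n_v(1-\pi_v).
$$

We also need

$$
\Gamma_v=\sum_\alpha j_\alpha^2(M_v^\alpha)^2=\sum_\alpha g_\alpha n_v^\alpha,\qquad g_\alpha=\sum_{\beta\ne\alpha}j_\beta^2,\qquad \delta^2\le g_\alpha\le2 . \tag{8}
$$

The lower bound in Eq. (8) is where DM interaction acts. For a pure Ising coupling, $g_z=0$.

For $0<\kappa\le1$, to be chosen later, define

$$
G=\sum_vG_v,\qquad G_v=R_vf(k_v),\qquad f(k)=f_0(k)+\kappa\,\mathbf 1[k=0],\qquad f_0(k)=\max\big(0,1-k/\sqrt b\big).
$$

**Lemma.** *There is an absolute constant $C_1\ge1$ such that*

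$$
\operatorname{Re}\langle[L,G]\rangle\ge\delta^2\langle\mathcal B\rangle+\frac{\kappa\delta^2}2\langle\mathcal S-\mathcal B\rangle-C_1\kappa\langle\mathcal B\rangle-C_1(1+\eta)b^{-1/4}\langle\mathcal S\rangle . \tag{9}
$$

The mechanism is as follows. Every occupied site contributes a positive term $\Gamma_v$ by creating children. Reabsorption of children cancels at most the contribution of the leaves. The extra weight $\kappa$ on a first child then restores a positive contribution from the leaves.

*Proof.* Throughout, $C$ denotes an absolute constant.

*Step 0: elementary bounds.* The Cauchy-Schwarz inequality gives $c_v^{\alpha\dagger}c_v^\alpha\le k_v$. Also,

$$
[c_v^\alpha,c_v^{\beta\dagger}]=\mathbf 1[\alpha=\beta]\,(1-k_v/b)-\frac1b\sum_{w\in\mathrm{ch}(v)}a_w^{\beta\dagger}a_w^\alpha . \tag{10}
$$

On the subspace $k_v=k$ we therefore have

$$
\|R_v\|\le3\sqrt{k+1},\qquad\|R_v^\dagger\|\le3\sqrt k,\qquad\|\theta_v^\alpha\|\le k/\sqrt b . \tag{11}
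$$

Since $f(k)=0$ for $k\ge\sqrt b$, it follows that $\|G_v\|\le Cb^{1/4}$.

Let $m_v=n_v+k_v$, so that $\sum_vm_v=2\mathcal S$. Suppose that $X_v$ changes $m_v$ by at most 2. Suppose also that its block from $m_v=m$ to $m_v=m'$ has norm at most $\zeta m$ and vanishes for $m'=0$. Then

$$
\Big|\sum_v\langle X_v\rangle\Big|\le C\zeta\langle\mathcal S\rangle . \tag{12}
$$

Indeed, for the components of $\psi$ in these eigenspaces, $2m\|\psi_m\|\|\psi_{m'}\|\le m\|\psi_m\|^2+3m'\|\psi_{m'}\|^2$. We call $X_v$ *negligible* if it meets these conditions with $\zeta\le C(1+\eta)b^{-1/4}$.

Two stars overlap only if they coincide or their centres are parent and child. Writing $p=p(v)$ for the parent of $v$, we get

$$
[L,G]=\sum_v\Big([R_v+R_v^\dagger,G_v]+[U_v+L_h,G_v]+[L_p,G_v]+[L_v,G_p]\Big). \tag{13}
$$

*Step 1: the second term of Eq. (13).* Only the fields on the star of $v$ contribute, and they have norm at most $2\eta m/\sqrt b$ on $m_v=m$. By Eq. (11), the blocks of $[U_v+L_h,G_v]$ have norm at most $C(1+\eta)m^{3/2}/\sqrt b$. They vanish unless $1\le m\le2\sqrt b$, and the output always has $k_v\ge1$. This term is negligible.

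*Step 2: the parent-child terms.* Only the bond $(p,v)$ of $L_p$ fails to commute with $G_v$. Using $G_v=n_vG_vn_v$,

$$
[L_p,G_v]=\frac1{\sqrt b}\sum_\alpha j_\alpha\Big(K_p^\alpha[M_v^\alpha,G_v]+M_p^\alpha a_v^\alpha G_v-M_p^\alpha R_va_v^{\alpha\dagger}f(k_v)\Big).
$$

The first two terms require $n_v=1$ on input, give $k_v\ge1$ on output, and have block norms at most $C\sqrt{m/b}$. They are negligible.

Next, $R_v$ and $R_v^\dagger$ commute with $k_p$, and $\theta_v^\alpha$ commutes with $G_p$. Hence

$$
[L_v,G_p]=\frac1{\sqrt b}\sum_\alpha j_\alpha M_p^\alpha(R_v+R_v^\dagger)a_v^{\alpha\dagger}f(k_p)+\sum_\alpha j_\alpha\theta_v^\alpha[K_v^\alpha,G_p].
$$

The term with $R_v^\dagger$ preserves $m_v$ and has block norms at most $C\sqrt{m/b}$. The last sum preserves $k_v$ and has norm at most $Cb^{-1/4}k$ on $k_v=k$. Both are negligible.

The two remaining terms combine into

$$
\frac1{\sqrt b}\sum_\alpha j_\alpha M_p^\alpha R_va_v^{\alpha\dagger}\big[f(k_p)-f(k_v)\big].
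$$

Restricted to inputs with $k_v\ge1$, this has block norms at most $C\sqrt{m/b}$ and is negligible. The part with $k_v=0$, summed over $v$, is

$$
Z=\sum_p\sum_\alpha j_\alpha\,d_p^{\alpha\dagger}M_p^\alpha\big[f(k_p)-f(0)\big],\qquad d_p^{\alpha\dagger}=\frac1{\sqrt b}\sum_{v\in\mathrm{ch}(p)}R_va_v^{\alpha\dagger}\pi_v .
$$

By the Cauchy-Schwarz inequality and Eq. (11),

$$
\|d_p^\alpha\psi\|^2\le\sum_{v\in\mathrm{ch}(p)}\|\pi_va_v^\alpha R_v^\dagger\psi\|^2\le9\sum_{v\in\mathrm{ch}(p)}\langle B_v\rangle .
$$

Moreover, $n_p[f(k_p)-f(0)]^2\le2\kappa^2B_p+2k_p/\sqrt b$. A second use of the Cauchy-Schwarz inequality, with $\mathcal B\le\mathcal S$, gives

$$
|\langle Z\rangle|\le C\langle\mathcal B\rangle^{1/2}\big(\kappa^2\langle\mathcal B\rangle+b^{-1/2}\langle\mathcal S\rangle\big)^{1/2}\le C\kappa\langle\mathcal B\rangle+Cb^{-1/4}\langle\mathcal S\rangle . \tag{14}
$$

*Step 3: the $f_0$ part of the first term.* Dropping the index $v$,

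$$
[R+R^\dagger,Rf_0(k)]=[R^\dagger,R]f_0(k)+R^2\big[f_0(k)-f_0(k+1)\big]+RR^\dagger\big[f_0(k)-f_0(k-1)\big].
$$

The increments of $f_0$ are at most $b^{-1/2}$, so the last two terms are negligible. For the first,

$$
[R^\dagger,R]=\sum_{\alpha,\beta}j_\alpha j_\beta\Big(M^\alpha M^\beta[c^\alpha,c^{\beta\dagger}]+[M^\alpha,M^\beta]\,c^{\beta\dagger}c^\alpha\Big). \tag{15}
$$

By Eq. (10) and $1-f_0(k)\le k/\sqrt b$, the first part of Eq. (15), multiplied by $f_0(k)$, equals $\Gamma_v$ plus a negligible term.

The second part commutes with $k_v$. Put $\varphi_v=f_0(k_v)^{1/2}\psi$. The contribution of the second part is at most, in absolute value,

$$
\sum_{\alpha\ne\beta}|j_\alpha j_\beta|\,\|c_v^\alpha\varphi_v\|\,\|c_v^\beta\varphi_v\|\le\sum_{\alpha\ne\beta}j_\beta^2\|c_v^\alpha\varphi_v\|^2=\sum_\alpha g_\alpha\|c_v^\alpha\varphi_v\|^2 . \tag{16}
$$

We now show that, to leading order, only leaves contribute to Eq. (16). Split $c_v^\alpha=c'+c''$, with

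$$
c'=\frac1{\sqrt b}\sum_{w\in\mathrm{ch}(v)}a_w^\alpha\pi_w,\qquad c''=\frac1{\sqrt b}\sum_{w\in\mathrm{ch}(v)}a_w^\alpha(1-\pi_w).
$$

The Cauchy-Schwarz inequality and $f_0\le1$ give $\|c'\varphi_v\|^2\le\sum_{w\in\mathrm{ch}(v)}\langle n_w^\alpha\pi_w\rangle$.

The projectors $\pi_w$, $w\in\mathrm{ch}(v)$, commute with $c''$ and with $k_v$. In a joint eigenspace where exactly $q$ of them vanish, $c''$ has only $q$ terms, so $c''^\dagger c''\le qk_v/b$. Now $k_v<\sqrt b$ on $\varphi_v$, and $q\le\sum_{w\in\mathrm{ch}(v)}k_w$. Therefore

$$
\|c''\varphi_v\|^2\le b^{-1/2}\sum_{w\in\mathrm{ch}(v)}\langle k_w\rangle .
$$

Summing over $v$ and using the triangle inequality, we find

$$
\sum_v\|c_v^\alpha\varphi_v\|^2\le\sum_w\langle n_w^\alpha\pi_w\rangle+3b^{-1/4}\langle\mathcal S\rangle .
$$

The weights $g_\alpha$ in Eq. (16) are exactly those in $\Gamma_w$. Up to an error $Cb^{-1/4}\langle\mathcal S\rangle$, the $f_0$ part thus contributes at least

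$$
\sum_v\langle\Gamma_v\rangle-\sum_w\langle\Gamma_w\pi_w\rangle=\sum_v\langle\Gamma_v(1-\pi_v)\rangle\ge\delta^2\langle\mathcal B\rangle . \tag{17}
$$

*Step 4: the $\kappa$ part of the first term.* Since $\pi R=0$,

$$
[R+R^\dagger,R\pi]=R^\dagger R\pi+R^2\pi-R\pi R^\dagger .
$$

Equation (10) gives $R^\dagger R\pi=\Gamma\pi$. By Eq. (11), $\langle R\pi R^\dagger\rangle\le9\langle B_v\rangle$, and

$$
|\langle R^2\pi\rangle|\le\tfrac12\|R\pi\psi\|^2+\tfrac12\big\|R^\dagger\mathbf 1[k=2]\psi\big\|^2\le\tfrac12\langle\Gamma\pi\rangle+9\langle B_v\rangle .
$$

After summing over $v$, this part contributes at least

$$
\tfrac12\kappa\delta^2\langle\mathcal S-\mathcal B\rangle-18\kappa\langle\mathcal B\rangle . \tag{18}
$$

Adding Eqs. (14), (17), (18) and the negligible terms proves Eq. (9). ∎

**Lower bound in Theorem 1.** Choose $\kappa=\delta^2/(2C_1)$ and $C_0=(8C_1^2)^4$. Under condition (3), the Lemma gives

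$$
\operatorname{Re}\langle[L,G]\rangle\ge\frac{\delta^4}{8C_1}\langle\mathcal S\rangle .
$$

Let $A=i(G-G^\dagger)$. The blocks of $G_v$ have norm at most $6\sqrt m$, so Eq. (12) gives $|\langle A\rangle|\le C_2\langle\mathcal S\rangle$ with an absolute constant $C_2$. For $\psi=W_t$,

$$
\frac d{dt}\langle A\rangle=2\Lambda\sqrt b\,\operatorname{Re}\langle[L,G]\rangle .
$$

Put $y=\langle A\rangle/C_2$ and $c_0=1/(4C_1C_2)$. Then $|y|\le S$ and

$$
\dot y\ge\lambda_-S\ge\lambda_-\max(1,|y|).
$$

The function $\Phi(y)=\int_0^ydx/\max(1,|x|)$ therefore increases at rate at least $\lambda_-$. Since $|\Phi(y)|\le1+\ln S$, we conclude that

$$
1+\ln S(t)\ge\lambda_-t-1-\ln S(0).
$$

This completes the proof of Theorem 1. ∎

**Finite systems.** Regular graphs on $N$ sites whose girth (shortest cycle length) is of order $\ln N$ exist in every degree $b+1\ge3$ [19].

**Corollary.** *Assume $J_\perp>0$ and Eq. (3). Let the graph have $N$ sites and girth at least $\xi\ln N$, with $\xi>0$, and let $W$ be a single-site Pauli operator. There is $\gamma>0$, depending only on $\xi$, $b$ and the couplings, such that for all large $N$,*

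$$
e^{\lambda_-t-3}\le S(t)\le e^{2\sqrt2\,\Lambda(b+1)t}\qquad\text{for }0\le t\le\gamma\ln N/\lambda_- .
$$

*In particular, the time needed to reach size $e^{-3}N^\gamma$ is $\Theta(\ln N)$.*

*Proof.* Equation (7) holds on any graph, because the DM phase can be removed from each bond separately in that estimate. The adjacency matrix now has norm $b+1$, which gives the upper bound.

For the lower bound, let $r=\lfloor\text{girth}/2\rfloor-1$. The ball of radius $r$ around $W$ is a tree. Extend its couplings to the Bethe lattice and apply Eq. (6) to both systems.

The ball contains at most $(b+1)^{r+1}$ sites. Hence the two sums of $s_v$ over the ball differ by at most $C'(C't/r)^r$, with $C'$ depending only on $b$ and the couplings. For $t\le r/(2C')$, Eq. (6) bounds the sum of $s_v$ outside the ball on the Bethe lattice in the same way, after enlarging $C'$. For these times Theorem 1 gives $S(t)\ge e^{\lambda_-t-2}-2C'2^{-r}$, and the claim follows. ∎

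**Temperature.** We now turn to the fidelity OTOC of Ref. [3], on a finite graph. Let $W$ be a Pauli operator, $V=\vec e\cdot\vec\sigma_v$ with $|\vec e\,|=1$, and $\rho$ an initial state. Define

$$
F_v(t)=\big\|\sqrt{\rho_a}\sqrt{\rho_b}\big\|_1,\qquad\rho_a=W_tV\rho VW_t,\qquad\rho_b=VW_t\rho W_tV .
$$

With $\Omega=W_tVW_tV$, unitary invariance gives

$$
F_v=\|\sqrt\rho\,\Omega\sqrt\rho\|_1\ge\operatorname{Re}\operatorname{Tr}(\rho\,\Omega)\ge1-\tfrac12\|[W_t,V]\|_\infty^2 . \tag{19}
$$

On a chain with $V$ and $W$ at opposite ends, Eqs. (6) and (19) keep $F_v$ near 1 for a time proportional to the length, whatever the initial state. The branching geometry is thus essential.

Following the idea of randomized measurements [20], we prepare a state $\rho_0$ and apply an independent Haar-random rotation to each spin to obtain $\rho$. We also choose $\vec e$ uniformly, and write $\mathbb E$ for the joint average. Expand

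$$
\sqrt{\rho_0}=2^{-N/2}\sum_{\mathsf Q}r_{\mathsf Q}\mathsf Q
$$

in Pauli strings, so that $\sum_{\mathsf Q}r_{\mathsf Q}^2=1$. Define

$$
\chi=\min_w\chi_w,\qquad\chi_w=\sum_{\mathsf Q:\,w\in\operatorname{supp}\mathsf Q}r_{\mathsf Q}^2 .
$$

The size distribution of $\sqrt{\rho_0}$ is also used, to bound scrambling from above, in Ref. [10].

**Theorem 2.** *For every $\rho_0$, $v$ and $t$,*

$$
\frac\chi5\,s_v(t)\le\mathbb E\big[1-F_v(t)\big]\le\frac43\,s_v(t). \tag{20}
$$

*Suppose that $\rho_0\propto e^{-H_0/T}$, where $0<T<\infty$ and $H_0$ has the form (1) with $J_\perp>0$. The couplings of $H_0$ may differ from those of $H$. Then $\chi$ has a positive lower bound that depends only on $T$, $b$ and the couplings of $H_0$.*

*Proof.* Put $\nu=\frac14\|[W_t,V]\|^2$, so that $\tau(\Omega)=1-2\nu$. We can write $\nu=s_v-\vec e^{\,\mathsf T}\Xi\,\vec e$, where $\Xi_{\alpha\beta}=\operatorname{Re}\langle a_v^{\alpha\dagger}a_v^\beta\rangle$ is positive semidefinite with trace $s_v\le1$. Averages over the sphere give

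$$
\mathbb E\,\vec e^{\,\mathsf T}\Xi\vec e=\frac{s_v}3,\qquad\mathbb E\,(\vec e^{\,\mathsf T}\Xi\vec e)^2=\frac{s_v^2+2\operatorname{Tr}\Xi^2}{15}\le\frac{s_v^2}5 .
$$

It follows that

$$
\mathbb E\,\nu=\tfrac23s_v,\qquad\mathbb E\,\nu(1-\nu)\ge\tfrac23s_v(1-s_v)+\tfrac2{15}s_v^2\ge\tfrac2{15}s_v . \tag{21}
$$

The average of $\rho$ is maximally mixed. The first inequality of Eq. (19) therefore gives $\mathbb E[1-F_v]\le2\,\mathbb E\nu$, which is the upper bound.

For the lower bound, Hölder's inequality applied to $\rho^{1/4}(\rho^{1/4}\Omega\rho^{1/4})\rho^{1/4}$ gives

$$
F_v^2\le\mathcal A:=\operatorname{Tr}(\sqrt\rho\,\Omega\sqrt\rho\,\Omega^\dagger).
$$

Hence $1-F_v\ge(1-\mathcal A)/2$. Write $\Omega=\sum_{\mathsf P}\omega_{\mathsf P}\mathsf P$, with $\sum_{\mathsf P}|\omega_{\mathsf P}|^2=1$. Averaging over the rotations removes the cross terms in $\mathsf Q$ and replaces each $\mathsf Q$ by a uniformly random string with the same support. At fixed $\vec e$,

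$$
1-\mathbb E\mathcal A=\sum_{\mathsf P,\mathsf Q}|\omega_{\mathsf P}|^2r_{\mathsf Q}^2\Big[1-(-\tfrac13)^{|\operatorname{supp}\mathsf P\,\cap\,\operatorname{supp}\mathsf Q|}\Big]\ge\tfrac89\chi\big(1-\tau(\Omega)^2\big)=\tfrac{32}9\chi\,\nu(1-\nu).
$$

With Eq. (21), this yields $\mathbb E[1-F_v]\ge\frac{32}{135}\chi s_v\ge\chi s_v/5$.

It remains to bound $\chi_w$ for the thermal state. Let $\sigma=\sigma_w^z$. In an eigenbasis of $H_0$, let $\mu$ be the probability measure that gives weight $(\rho_0)_{ll}|\sigma_{il}|^2$ to the frequency $\omega=E_i-E_l$. Since $\int e^{-\omega/T}d\mu=1$,

$$
2\chi_w\ge1-\operatorname{Tr}(\sqrt{\rho_0}\,\sigma\sqrt{\rho_0}\,\sigma)=\frac12\int\big(1-e^{-\omega/2T}\big)^2d\mu . \tag{22}
$$

The operator $Y=[H_0,\sigma]$ acts only on $w$ and its neighbours, a region of Hilbert space dimension $d=2^{b+2}$. Its norm $\|Y\|$ is bounded away from zero because $J_\perp>0$. The moments of $\mu$ satisfy

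$$
\mu_2=\operatorname{Tr}(\rho_0Y^\dagger Y),\qquad\mu_4\le\|[H_0,Y]\|_\infty^2,
$$

and the bound on $\mu_4$ does not depend on $N$.

To bound $\mu_2$ from below, remove from $H_0$ all terms touching this region, and let $E$ be their total norm. The thermal state of the remaining Hamiltonian is maximally mixed on the region, and its relative entropy to $\rho_0$ is at most $2E/T$. By monotonicity under the partial trace, the eigenvalues $p_i$ of $\rho_0$ reduced to the region obey

$$
-\ln d-\frac1d\sum_i\ln p_i\le2E/T .
$$

Each $p_i$ is thus at least $\exp[-d(2E/T+\ln d)]$, so $\mu_2$ is bounded below independently of $N$. The Paley-Zygmund inequality gives $\mu(\omega^2\ge\mu_2/2)\ge\mu_2^2/(4\mu_4)$. Inserting this in Eq. (22) completes the proof. ∎

On the graphs of the Corollary, $\sum_v\mathbb E[1-F_v(t)]$ therefore grows exponentially up to a time of order $\ln N$, at every finite temperature. It differs from $S(t)$ by a factor bounded uniformly in $t$ and $N$.

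This factor must vanish as $T\to\infty$, since $F_v=1$ for the maximally mixed state. That is consistent with the slowing reported in Ref. [3]. In the randomized protocol, however, neither the temperature nor the DM term of the initial state affects the exponential rate. The rate is set by the Hamiltonian that generates the evolution.

## III. Conclusion

We have proved that the XXZ Hamiltonian with DM interaction scrambles exponentially on Bethe lattices of large fixed coordination number. The Lyapunov exponent is of order $\sqrt{b(J^2+D^2)}$ when the transverse couplings dominate, and DM interaction makes it positive in an Ising model that otherwise does not scramble. For the fidelity OTOC in random local frames, a finite temperature changes only the prefactor.

Three limitations remain. The constants were not optimized, and the proof does not reach small coordination numbers. On finite graphs we obtain size of order $N^\gamma$ in logarithmic time, but not saturation at size of order $N$. Finally, Theorem 2 uses random local rotations, so it does not determine the Lyapunov exponent of an unrotated equilibrium state.
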